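# Sharp Lieb–Thirring inequalities for higher order operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every integer $l\ge2$ and every $\gamma\ge 3/2$ we prove the Lieb–Thirring inequality for $(-\partial^2)^l-V$ on the line with the semiclassical constant, which is best possible. This settles the case $l=2$, $\gamma\ge7/4$ left open by Förster and Östensson. We also lower their constant at the critical exponent for every real $l>1$, and extend their critical inequality to all dimensions $d<2l$. Finally, we record that the semiclassical constant is sharp for all $l$ and $d$ when $\gamma\geq3$.

## 1. Introduction and results

Let $l>0$, $\kappa=d/(2l)$ and $\nu=1-\kappa$. Let $-E_1\le -E_2\le\dots<0$ be the negative eigenvalues of $(-\Delta)^l-V$ on $\mathbb R^d$. We consider the inequality
$$
\sum_j E_j^\gamma\le L\int_{\mathbb R^d}\operatorname{tr}V_+(x)^{\gamma+\kappa}\,dx. \tag{1}
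$$
We write $L_{l,\gamma,d}$ for the best constant for scalar $V$. We write $L^{\rm op}_{l,\gamma,d}$ for the best constant when $V(x)$ is a compact self-adjoint operator on a separable Hilbert space. Weyl asymptotics give
$$
L^{\rm op}_{l,\gamma,d}\ge L_{l,\gamma,d}\ge L^{\rm cl}_{l,\gamma,d}
:=\frac{\Gamma(\gamma+1)\Gamma(\kappa+1)}{(4\pi)^{d/2}\,\Gamma(\frac d2+1)\,\Gamma(\gamma+\kappa+1)} .
$$

### Previous results

For $l=1$, the equality $L=L^{\rm cl}$ for $\gamma\ge3/2$ is due to Lieb and Thirring [LT] in one dimension and to Laptev and Weidl [LW] in all dimensions. For $l=d=1$ the sharp constant is also known at $\gamma=1/2$ [HLT] and, very recently, at $\gamma=1$ [RS]. See [OA] for the whole range $1/2<\gamma<3/2$.

For $l>1$, the best results known to me are the following.

* **Sharp constants.** None had been determined. Förster and Östensson [FÖ] record as open whether $L_{2,\gamma,1}=L^{\rm cl}_{2,\gamma,1}$ for $\gamma\ge7/4$. See [HLÖ, BCDM] for work motivated by the fourth order problem.
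* **The critical exponent $\gamma=\nu>0$.** Netrusov and Weidl [NW] proved $L_{l,\nu,d}<\infty$ for integer $l$. For $d=1$ and real $l>1$, [FÖ, Theorems 1.1 and 1.6] give
$$
L^{\rm op}_{2,3/4,1}\le\frac{3^{3/4}}4,\qquad L^{\rm op}_{l,\nu,1}\le c_l:=\frac12\max_{u\ge0}\frac{1+u}{1+u^l}. \tag{2}
$$
They lift these bounds to $d\ge2$, but only for $\gamma\ge1-1/(2l)$, which is larger than $\nu$.
* **The exponent $\gamma=1$.** Frank, Hundertmark, Jex and Nam [FHJN] give explicit bounds, larger than $L^{\rm cl}$, for all $l$ and $d$.

### New results

**Theorem 1.** *Let $d=1$ and let $l\ge2$ be an integer. Then*
$$
L_{l,\gamma,1}=L^{\rm cl}_{l,\gamma,1}\qquad\text{for all }\gamma\ge\tfrac32 .
$$
*Moreover, every $0\le V\in L^1(\mathbb R)$ satisfies the sharp reverse inequality*
$$
\sum_jE_j^{1/2}\ge L^{\rm cl}_{l,1/2,1}\int_{\mathbb R}V^{\frac12+\frac1{2l}}dx .
$$

Both statements follow from two trace formulas whose remainders have a definite sign, (11) and (12) below. The main new ingredient is a pointwise comparison: on the continuous spectrum, the modulus of the perturbation determinant is at least its semiclassical value. For $l=1$ the reverse inequality is due to Glaser, Grosse and Martin [GGM].

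**Theorem 2.** *Let $d\ge1$ and let $l>\max(1,d/2)$ be real. Then*
$$
L^{\rm op}_{l,\nu,d}\le C_{l,d}:=\frac{\Gamma(l-\frac d2)}{(4\pi)^{d/2}\,\Gamma(l)}\,\big(\kappa^\kappa\nu^\nu\big)^{1-l}.
$$
*One has $C_{2,1}=3^{-3/4}<3^{3/4}/4$, and $C_{l,1}<c_l$ for every $l>1$.*

A point interaction gives the lower bound $L^0_{l,\nu,d}=(2\pi)^{-d}\int(1+|\xi|^{2l})^{-1}d\xi$ for the critical constant [NW]. The table compares the bounds.

| $(l,d)$ | lower bound $L^0$ | Theorem 2 | [FÖ] |
|---|---|---|---|
| $(2,1)$ | $0.3536$ | $3^{-3/4}\approx0.4387$ | $0.5699$ |
| $(2,2)$ | $0.1250$ | $1/(2\pi)\approx0.1592$ | not covered |
| $(2,3)$ | $0.0563$ | $3^{-3/4}/(2\pi)\approx0.0698$ | not covered |
| $d=1$, $l\to\infty$ | $0.3183$ | $\sqrt{e/(2\pi)}\approx0.6577$ | $1$ |

For $d\ge2$ the bound is asymptotically sharp as $l\downarrow d/2$, since then $C_{l,d}/L^0_{l,\nu,d}\to1$. For $d\geq 2$ I know of no earlier proof of the critical inequality with non-integer $l$, or with operator-valued $V$.

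The higher-dimensional bounds [FÖ, Theorems 3.2 and 3.3] are deduced from (2) by lifting. They therefore hold with $C_{l,1}$ in place of the constants in (2), and are strictly improved for all their values of $\gamma$.

**Theorem 3.** *For all real $l>0$, all $d\ge1$ and all $\gamma\ge3$, one has $L^{\rm op}_{l,\gamma,d}=L^{\rm cl}_{l,\gamma,d}$.*

Theorem 3 is the phase space counterpart of a recent matrix inequality [NB, Theorem 9]; see [H] for a free probability version. That inequality states that $\operatorname{tr}f(A+B)\le\sum_{i,j}|\langle u_i,v_j\rangle|^2f(a_i+b_j)$ when $f''$ is convex, where $(a_i,u_i)$ and $(b_j,v_j)$ are the eigenpairs of the Hermitian matrices $A$ and $B$. I claim no novelty for this underlying inequality. I have not seen its consequence for (1) stated, and Section 4 gives a short direct proof.

The exact critical constants remain open. Theorem 1 is proved only for scalar potentials and integer $l$, and I do not know whether $3/2$ is the smallest admissible exponent. For $\gamma\ge1$ outside the ranges of Theorems 1 and 3, no improvement over [FHJN] is claimed.

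### Standard reductions

By the argument of Aizenman and Lieb [AL], the ratios $L_{l,\gamma,d}/L^{\rm cl}_{l,\gamma,d}$ and $L^{\rm op}_{l,\gamma,d}/L^{\rm cl}_{l,\gamma,d}$ are non-increasing in $\gamma$. So it suffices to prove the upper bounds in Theorems 1 and 3 for $\gamma=3/2$ and $\gamma=3$ respectively.

By the min–max principle we may assume $V\ge0$. Let
$$V_n=\mathbf 1_{|x|<n}\,P_n\min(V,n)P_n,$$
where $P_n$ are finite rank projections increasing to the identity of the auxiliary space. Then $\operatorname{tr}V_n^{q}\le\operatorname{tr}V^{q}$ for $q>0$. The quadratic forms converge on each finite-dimensional trial space, so $E_j(V)\le\liminf_n E_j(V_n)$. In the scalar case $V_n\uparrow V$, so the reverse inequality also passes to the limit.

We therefore assume from now on that **$V\ge0$ is bounded, compactly supported, and scalar or matrix-valued**, and we put $W=V^{1/2}$. Inner products are antilinear in the first argument.

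## 2. Proof of Theorem 1

In this section $d=1$, $l\ge2$ is an integer, $\kappa=1/(2l)\le1/4$, and $V$ is scalar with support in $[a,b]$. Put
$$
\zeta_j=ie^{-i\pi j/l}=\sin\frac{\pi j}l+i\cos\frac{\pi j}l\qquad(0\le j\le 2l-1).
$$
These are the roots of $\zeta^{2l}=(-1)^l$. We have $\zeta_l=-i$, and the set $\{\zeta_1,\dots,\zeta_{l-1}\}$ is invariant under complex conjugation. Also
$$
\rho:=\sum_{j=1}^{l-1}\zeta_j=\cot\pi\kappa>0 .
$$

### 2.1. Two determinants

For $k\in\mathbb C\setminus\{0\}$ and $0\le n\le l$, set $c=(2l\,k^{2l-1})^{-1}$ and
$$
G_n(x)=c\,\mathbf 1_{x>0}\sum_{j=0}^{2l-1}\zeta_je^{k\zeta_jx}-c\sum_{j=1}^{n}\zeta_je^{k\zeta_jx}.
$$
The sum of $\zeta_j^{r+1}$ over all $j$ is $0$ for $0\le r\le2l-2$, and is $2l(-1)^l$ for $r=2l-1$. Hence each $G_n$ belongs to $C^{2l-2}$ and is a fundamental solution of $(-\partial^2)^l-k^{2l}$.

Let $K_n$ be the operator on $L^2(a,b)$ with kernel $W(x)G_n(x-y)W(y)$. Convolution with $G_n$ maps $L^2(a,b)$ boundedly into $H^2(a,b)$, whose embedding into $L^2(a,b)$ is trace class. So $K_n$ is trace class, and we may define
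$$D_n(k)=\det(1-K_n).$$
We will use $D_l$ and $D_{l-1}$.

Let $u_j$ be the solution of
$$
(-\partial^2)^lu=(k^{2l}+V)u \tag{3}
$$
that equals $e^{k\zeta_jx}$ for $x\le a$. Then $u_j=e^{k\zeta_jx}+G_0*(Vu_j)$. It follows that $Wu_j=(1-K_0)^{-1}We^{k\zeta_jx}$, and that for $x\ge b$
$$
u_j(x)=\sum_{p=0}^{2l-1}M_{pj}e^{k\zeta_px},\qquad M_{pj}=\delta_{pj}+c\,\zeta_p\int e^{-k\zeta_py}V(y)u_j(y)\,dy .
$$
The Volterra operator $K_0$ has no non-zero eigenvalue, so $\det(1-K_0)=1$ and $\operatorname{Tr}K_0=0$. The difference $K_0-K_n$ is the sum of the $n$ rank one operators with kernels $c\,\zeta_jW(x)e^{k\zeta_j(x-y)}W(y)$. Factoring out $1-K_0$ gives
$$
D_n(k)=\det\,(M_{pj})_{p,j=1}^n . \tag{4}
$$
This is a formula of Jost–Pais type; compare [ÖY]. Since $u_j$ is entire in $k$, the function $D_n$ is analytic on $\mathbb C\setminus\{0\}$ with at most a pole at $0$.

In the sector $0<\arg k<\pi/l$, the real part of $k\zeta_j$ is positive for $1\le j\le l$ and negative for all other $j$. So in this sector $G_l$ decays in both directions and is the kernel of $((-\partial^2)^l-k^{2l})^{-1}$. By continuity, $G_l$ is even and $|G_l|\le l|c|$ on the closed sector.

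We have $\operatorname{Tr}K_l=G_l(0)\int V$. For any trace class $K$ with Hilbert–Schmidt norm $\|K\|_2\le1/2$,
$$
|\log\det(1-K)+\operatorname{Tr}K|\le\|K\|_2^2. \tag{5}
$$
Consequently $D_l(k)\to1$ uniformly as $k\to\infty$ in the closed sector.

### 2.2. The key lower bound

**Lemma 4.** *For $k>0$ the number $D_{l-1}(k)$ is positive, and*
$$
\log D_{l-1}(k)\ge\rho\int\big[(k^{2l}+V)^\kappa-k\big]dx .
$$

For $l=2$ the idea is simple. The solution $u=u_1$ of $u''''=(k^4+V)u$ is positive together with its first three derivatives. The inequality between arithmetic and geometric means gives
$$
\big(\log(uu'u''u''')\big)'=\frac{u'}u+\frac{u''}{u'}+\frac{u'''}{u''}+\frac{(k^4+V)u}{u'''}\ge4(k^4+V)^{1/4}.
$$
For general $l$ we run this argument in an exterior power. The sign pattern used there is familiar from total positivity [Ka], and the use of weighted means is in the spirit of the Donsker–Varadhan formula [DV].

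*Proof.* **Step 1: a first order system.** Let $e_0,\dots,e_{2l-1}$ be the standard basis of $\mathbb C^{2l}$. Define matrices $S_r$ by
$$S_re_r=e_{r-1}\quad(1\le r\le 2l-1),\qquad S_0e_0=(-1)^le_{2l-1},\qquad S_re_{r'}=0\quad(r'\ne r).$$
In terms of $y=(u,u'/k,\dots,u^{(2l-1)}/k^{2l-1})$, equation (3) reads
$$
y'=k\sum_{r=0}^{2l-1}w_r(x)S_r\,y,\qquad w_0=1+\frac V{k^{2l}},\quad w_r=1\ \ (r\ge1).
$$
The matrix $S=\sum_rS_r$ is real orthogonal. The vectors $v_j=(2l)^{-1/2}(1,\zeta_j,\dots,\zeta_j^{2l-1})$ form an orthonormal basis, with $Sv_j=\zeta_jv_j$ and $S^{T}v_j=\bar\zeta_jv_j$.

**Step 2: the exterior power.** Put $n=l-1$. The space $\bigwedge^n\mathbb C^{2l}$ has the orthonormal basis $e_I=e_{r_1}\wedge\dots\wedge e_{r_n}$, where $I=\{r_1<\dots<r_n\}$. Let $B_r$ be the derivation induced by $S_r$:
$$B_r(f_1\wedge\dots\wedge f_n)=\sum_{p}f_1\wedge\dots\wedge S_rf_p\wedge\dots\wedge f_n.$$
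Read indices modulo $2l$. If $r\in I$ and $r-1\notin I$, then
$$B_re_I=e_{(I\setminus\{r\})\cup\{r-1\}},$$
and otherwise $B_re_I=0$. The sign needs checking only for $r=0$, where it is $(-1)^l(-1)^{n-1}=+1$. Thus **every $B_r$ has non-negative entries**. Moreover $(B_{r+1})_{I+1,J+1}=(B_r)_{IJ}$.

The coordinates of $v_1\wedge\dots\wedge v_n$ are Vandermonde determinants. With $q_r=e^{-i\pi r/l}$ we have $\zeta_j^r=\zeta_1^rq_r^{j-1}$ and
$$q_{r'}-q_r=-2i\,e^{-i\pi(r+r')/(2l)}\sin\frac{\pi(r'-r)}{2l}.$$
The phases that depend on $I$ cancel, because $\zeta_1e^{-i\pi(n-1)/(2l)}=1$. Hence, with $\omega=i^{n(n-1)/2}$, the unit vector $\Omega=\omega\,v_1\wedge\dots\wedge v_n$ has coordinates
$$
\Omega_I=(2l)^{-n/2}\prod_{r,r'\in I,\ r<r'}|q_{r'}-q_r|>0 .
$$
In particular $\Omega_{I+1}=\Omega_I$. By Step 1, the matrix $B=\sum_rB_r$ satisfies $B\Omega=B^T\Omega=\rho\,\Omega$. Therefore
$$
\mathbb P(r,I,J)=\rho^{-1}\,\Omega_I(B_r)_{IJ}\,\Omega_J
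$$
is a probability distribution. Under it, $I$ and $J$ have the same law $(\Omega_I^2)_I$. By the cyclic symmetry, $r$ is uniformly distributed on $\{0,\dots,2l-1\}$.

**Step 3: the differential inequality.** Let $y_j$ correspond to $u_j$, and put $Y=\omega(2l)^{-n/2}\,y_1\wedge\dots\wedge y_n$. Then $Y'=k\sum_rw_rB_rY$. By (4) and the orthonormality of the $v_j$,
$$
Y(a)=e^{k\rho a}\,\Omega,\qquad\langle\Omega,Y(b)\rangle=e^{k\rho b}D_{l-1}(k). \tag{6}
$$
The coefficient matrix has non-negative entries, so $Y_I(x)\ge Y_I(a)>0$ for $x\ge a$.

Put $\eta_I=Y_I/\Omega_I$. By Jensen's inequality, for almost every $x$,
$$
\frac d{dx}\sum_I\Omega_I^2\log\eta_I
=k\rho\;\mathbb E\Big[w_r\frac{\eta_J}{\eta_I}\Big]
\ge k\rho\,\exp\mathbb E\big[\log w_r+\log\eta_J-\log\eta_I\big].
$$
The last two terms have the same expectation, and $\mathbb E\log w_r=\kappa\log w_0$. So the right side equals $k\rho\,w_0^\kappa=\rho\,(k^{2l}+V)^\kappa$.

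Integrating over $[a,b]$ and using Jensen's inequality once more, we get
$$
\log\langle\Omega,Y(b)\rangle=\log\sum_I\Omega_I^2\eta_I(b)\ge\sum_I\Omega_I^2\log\eta_I(b)\ge k\rho a+\rho\int_a^b(k^{2l}+V)^\kappa dx .
$$
Together with (6), this proves the lemma. ∎

The next lemma expresses the fact that a transmission coefficient has modulus at most one.

**Lemma 5.** *For $k>0$ one has $|D_l(k)|\ge D_{l-1}(k)$.*

*Proof.* Here $c>0$, the function $G_{l-1}$ is real, and $G_l=G_{l-1}+ice^{-ikx}$ is even. With $f_\pm=We^{\pm ikx}$ it follows that
$$
K_{l-1}=K_l-ic\,|f_-\rangle\langle f_-|,\qquad
\frac{K_l-K_l^*}{2i}=\frac c2\big(|f_+\rangle\langle f_+|+|f_-\rangle\langle f_-|\big).
$$
If $K_l\psi=\psi$, the second identity gives $\psi\perp f_-$. Then $K_{l-1}\psi=\psi$, and so $\psi=0$ by Lemma 4. Thus $1-K_l$ is invertible.

Let $\psi=(1-K_l)^{-1}f_-$ and $\sigma=\langle f_-,\psi\rangle=\langle(1-K_l)\psi,\psi\rangle$. Then $D_{l-1}=(1+ic\sigma)D_l$, and
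$$\operatorname{Im}\sigma=\operatorname{Im}\langle\psi,K_l\psi\rangle\ge\tfrac c2|\sigma|^2.$$
Hence $|1+ic\sigma|^2=1-2c\operatorname{Im}\sigma+c^2|\sigma|^2\le1$. ∎

### 2.3. Trace formulas

For $\operatorname{Re}s\ge0$, $s\neq0$, put $D(s)=D_l(e^{i\pi/(2l)}s^{1/l})$, so that $k^{2l}=-s^2$. For $\operatorname{Re}s>0$ this is the perturbation determinant
$$
D(s)=\det\big(1-W((-\partial^2)^l+s^2)^{-1}W\big).
$$
It satisfies $D(\bar s)=\overline{D(s)}$. Its zeros, counted with multiplicity, are the numbers $s_j=E_j^{1/2}$ (see [GK, Ch. IV, §3]). There are finitely many of them, because $D_l$ is meromorphic on $\mathbb C$ and tends to $1$ at infinity in the sector.

The point $s=-it$ with $t>0$ corresponds to $k=t^{1/l}>0$. Lemmas 4 and 5 therefore give
$$
\delta(t):=\log|D(\pm it)|-\phi(t)\ \ge\ 0,\qquad\text{where}\quad\phi(t):=\rho\int\big[(t^2+V)^\kappa-t^{2\kappa}\big]dx\geq 0. \tag{7}
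$$

Consider
$$
h(s)=\log|D(s)|+\sum_j\log\Big|\frac{s+s_j}{s-s_j}\Big| .
$$
This function is harmonic in the right half-plane, continuous up to the boundary except at $0$, and tends to $0$ at infinity. Near $0$ it has the form $\mu\log|s|$ plus a continuous function, for some real $\mu$. So $h-\mu\log|s/(s+1)|$ is bounded and continuous on the closed half-plane. Both this difference and $\log|s/(s+1)|$ are Poisson integrals of their boundary values. Hence
$$
h(s)=\frac2\pi\int_0^\infty\frac s{s^2+t^2}\big(\phi(t)+\delta(t)\big)dt\qquad(s>0). \tag{8}
$$
We now expand (8) as $s\to+\infty$.

**The left side.** For $k^{2l}=-s^2$,
$$G_l(0)=\frac1{2\pi}\int\frac{d\xi}{\xi^{2l}+s^2}=\frac{\kappa\,s^{2\kappa-2}}{\sin\pi\kappa},\qquad
\|K_l\|_2^2\le\|V\|_\infty\|V\|_1\|G_l\|_{L^2}^2=O(s^{2\kappa-4}).$$
The last quantity is $o(s^{-3})$ because $\kappa<1/2$. By (5),
$$
h(s)=\frac2s\sum_js_j-\frac{\kappa\,s^{2\kappa-2}}{\sin\pi\kappa}\int V+\frac2{3s^3}\sum_js_j^3+o(s^{-3}). \tag{9}
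$$

**The contribution of $\phi$.** Put
$$R(t)=\kappa\rho\,t^{2\kappa}\int V-t^2\phi(t).$$
This is non-negative by concavity of $v\mapsto(t^2+v)^\kappa$. For $0<\kappa<1/2$ we have
$$
\rho\int_0^\infty\big[(t^2+1)^\kappa-t^{2\kappa}\big]dt=\frac\rho2\,\frac{\Gamma(\frac12)\Gamma(-\kappa-\frac12)}{\Gamma(-\kappa)}=\pi L^{\rm cl}_{l,1/2,1},
$$
$$
\rho\int_0^\infty t^2\big[t^{2\kappa}+\kappa t^{2\kappa-2}-(t^2+1)^\kappa\big]dt=-\frac\rho2\,\frac{\Gamma(\frac32)\Gamma(-\kappa-\frac32)}{\Gamma(-\kappa)}=\frac\pi3L^{\rm cl}_{l,3/2,1}.
$$
For the first equality in each line, substitute $u=t^{-2}$ and integrate by parts once, respectively twice, to reach Euler's Beta integral. The second equality follows from the reflection formula and $\rho=\cot\pi\kappa$.

Write $\Lambda_\gamma=L^{\rm cl}_{l,\gamma,1}\int V^{\gamma+\kappa}dx$. By scaling and Tonelli's theorem, $\int_0^\infty\phi=\pi\Lambda_{1/2}$ and $\int_0^\infty R=\frac\pi3\Lambda_{3/2}$. Now use
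$$
\frac{s\,\phi(t)}{s^2+t^2}=\frac{\phi(t)}s-\frac{\kappa\rho\,t^{2\kappa}\int V}{s(s^2+t^2)}+\frac{R(t)}{s(s^2+t^2)},
\qquad
\frac2\pi\int_0^\infty\frac{t^{2\kappa}\,dt}{s^2+t^2}=\frac{s^{2\kappa-1}}{\cos\pi\kappa}.
$$
With dominated convergence for the term containing $R$, we obtain
$$
\frac2\pi\int_0^\infty\frac{s\,\phi(t)}{s^2+t^2}dt=\frac2s\Lambda_{1/2}-\frac{\kappa\,s^{2\kappa-2}}{\sin\pi\kappa}\int V+\frac2{3s^3}\Lambda_{3/2}+o(s^{-3}). \tag{10}
$$

**Conclusion.** The terms of order $s^{2\kappa-2}$ in (9) and (10) are equal. So (8) gives
$$
\frac1\pi\int_0^\infty\frac{s^2}{s^2+t^2}\,\delta(t)\,dt=\Big(\sum_js_j-\Lambda_{1/2}\Big)+\frac1{3s^2}\Big(\sum_js_j^3-\Lambda_{3/2}\Big)+o(s^{-2}).
$$
Since $\delta\ge0$, monotone convergence as $s\to\infty$ yields
$$
\sum_jE_j^{1/2}=L^{\rm cl}_{l,1/2,1}\int V^{\frac12+\kappa}dx+\frac1\pi\int_0^\infty\delta(t)\,dt. \tag{11}
$$
Subtract this limit from both sides of the expansion and multiply by $s^2$. The left side becomes $-\frac1\pi\int_0^\infty\frac{s^2t^2}{s^2+t^2}\delta(t)\,dt$. A second application of monotone convergence yields
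$$
\sum_jE_j^{3/2}=L^{\rm cl}_{l,3/2,1}\int V^{\frac32+\kappa}dx-\frac3\pi\int_0^\infty t^2\delta(t)\,dt. \tag{12}
$$
By (7), these identities give both inequalities of Theorem 1. The constants are sharp by Weyl asymptotics for $\alpha V$ as $\alpha\to\infty$, with $0\le V\in C_c^\infty$. ∎

## 3. Proof of Theorem 2

We follow the majorization scheme of [HLT, HLW, FÖ]. In [FÖ] the resolvent symbol is bounded by a Cauchy density, which is integrable only for $d=1$. We use instead
$$
g_y(\xi)=\frac{y^{2l-d}}{(|\xi|^2+y^2)^l},\qquad y>0,
$$
which has the same decay as the resolvent symbol. The convolution identity for Cauchy densities is replaced by a maximum principle.

The operator $\mathcal L_y=Wg_y(-i\nabla)W$ is non-negative, and its trace does not depend on $y$:
$$
\operatorname{Tr}\mathcal L_y=\int g_y\,\frac{d\xi}{(2\pi)^d}\int\operatorname{tr}V\,dx=\frac{\Gamma(l-\frac d2)}{(4\pi)^{d/2}\,\Gamma(l)}\int\operatorname{tr}V\,dx. \tag{13}
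$$
Let $\lambda_1(y)\ge\lambda_2(y)\ge\dots$ be its eigenvalues. Put $\Sigma_n(y)=\sum_{j\le n}\lambda_j(y)$, with $\Sigma_0=0$.

**Lemma 6.** *Each $\Sigma_n$ is non-increasing in $y$.*

*Proof.* Direct differentiation gives
$$
\Delta_\xi\, g_y+\partial_y^2g_y+\frac{1+d-2l}{y}\,\partial_yg_y=0 . \tag{14}
$$
(This is the extension equation of [CS], and $g_y$ is a multiple of its Poisson kernel. The computation is valid for every $l$.)

Fix $0<y_0<y_1$. Let $f_1,\dots,f_n$ be orthonormal eigenvectors for the $n$ largest eigenvalues of $\mathcal L_{y_1}$. Put $m=\sum_j|\widehat{Wf_j}|^2\in L^1(\mathbb R^d)$ and
$$
U(\eta,y)=\int g_y(\xi-\eta)\,m(\xi)\,d\xi=\sum_{j=1}^n\big\langle e^{-i\eta\cdot x}f_j,\ \mathcal L_y\,e^{-i\eta\cdot x}f_j\big\rangle .
$$
The vectors $e^{-i\eta\cdot x}f_j$ are orthonormal. So Ky Fan's principle gives $0\le U(\eta,y)\le\Sigma_n(y)$. Also $U(0,y_1)=\Sigma_n(y_1)$.

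On $\{y\ge y_0\}$ the function $U$ is smooth and solves (14) in the variables $(\eta,y)$. It tends to $0$ as $|\eta|+y\to\infty$, by dominated convergence and the bound $g_y(\xi)\le(|\xi|^2+y^2)^{-d/2}$. The weak maximum principle on large half-balls gives
$$\Sigma_n(y_1)=U(0,y_1)\le\sup_\eta U(\eta,y_0)\le\Sigma_n(y_0).\qquad∎$$

For $0<\theta<1$ and $u\ge0$, Hölder's inequality gives
$$
Q_\theta(u):=\big(\theta^{1-1/l}u+(1-\theta)^{1-1/l}\big)^l\le1+u^l, \tag{15}
$$
with equality when $u^l=\theta/(1-\theta)$. Take $\theta=\kappa$ and $u=|\xi|^2E^{-1/l}$. We obtain
$$
\frac{E^\nu}{|\xi|^{2l}+E}\le A\,g_{y(E)}(\xi),\qquad A=(\kappa^\kappa\nu^\nu)^{1-l},\quad y(E)^2=(\nu/\kappa)^{1-1/l}E^{1/l}.
$$
By the Birman–Schwinger principle, the $j$-th eigenvalue of $W((-\Delta)^l+E_j)^{-1}W$ equals $1$. With $y_j=y(E_j)$, it follows that $E_j^\nu\le A\lambda_j(y_j)$.

We have $\lambda_1(y_1)=\Sigma_1(y_1)$. For $j\ge2$ we have $y_j\le y_{j-1}$, so Lemma 6 gives
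$$
\lambda_j(y_j)=\Sigma_j(y_j)-\Sigma_{j-1}(y_j)\le\Sigma_j(y_j)-\Sigma_{j-1}(y_{j-1}).
$$
Summing, we get $\sum_{j\le n}E_j^\nu\le A\,\Sigma_n(y_n)\le A\operatorname{Tr}\mathcal L_{y_n}$ for every $n$. By (13), this proves $L^{\rm op}_{l,\nu,d}\le C_{l,d}$.

**Comparison with (2).** Let $d=1$. For $l=2$ the formula gives $C_{2,1}=\frac14\cdot4\cdot3^{-3/4}=3^{-3/4}$. This is smaller than $3^{3/4}/4$ because $16<27$.

For general $l>1$, the maximum in (2) is attained at some $u_0>0$. So $\tau(u)=(1+u)/(2c_l)$ is the tangent to $1+u^l$ at $u_0$. Choose $\theta$ so that equality holds in (15) at $u_0$. Then $\tau$ is also the tangent at $u_0$ to the strictly convex function $Q_\theta$, and so $\tau(u)<Q_\theta(u)$ for $u\ne u_0$. Hence
$$
c_l=\frac1{2\pi}\int\frac{d\xi}{\tau(\xi^2)}>\frac1{2\pi}\int\frac{d\xi}{Q_\theta(\xi^2)}=\frac{\Gamma(l-\frac12)}{2\sqrt\pi\,\Gamma(l)}\big(\theta^\kappa(1-\theta)^\nu\big)^{1-l}\ge C_{l,1}.
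$$
The last step uses that $\theta^\kappa(1-\theta)^\nu$ is largest at $\theta=\kappa$. ∎

## 4. Proof of Theorem 3

Let $T=(-\Delta)^l$. For $t\ge0$ put
$$
X_t=(V-t)_+-(T-t)_+,\qquad\Pi_t=\mathbf 1_{[0,t]}(T).
$$
The operator $(V-t)_+$ is compact relative to $(T-t)_+$, so the positive spectrum of $X_t$ is discrete. Let $\mu_1(t)\ge\mu_2(t)\ge\dots$ be the positive eigenvalues, extended by zeros.

Fix $N$ and put $\Phi(t)=\sum_{j\le N}\mu_j(t)^3$. Then $\Phi(0)=\sum_{j\le N}E_j^3$, and $\Phi(t)=0$ for $t\ge\|V\|_\infty$. Since $\|X_t-X_{t'}\|\le2|t-t'|$, the function $\Phi$ is Lipschitz.

Let $t$ be a point where $\Phi$ is differentiable. Let $\psi_j$ be orthonormal eigenvectors for the non-zero $\mu_j(t)$ with $j\le N$. For $\varepsilon>0$, the spectral theorem gives
$$
(V-t-\varepsilon)_+\ge(V-t)_+-\varepsilon,\qquad (T-t)_+-(T-t-\varepsilon)_+\ge\varepsilon(1-\Pi_{t+\varepsilon}).
$$
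So $X_{t+\varepsilon}\ge X_t-\varepsilon\Pi_{t+\varepsilon}$. By Ky Fan's principle, and because $x\mapsto x_+^3$ is convex and non-decreasing,
$$
\Phi(t+\varepsilon)\ge\sum_j\langle\psi_j,X_{t+\varepsilon}\psi_j\rangle_+^3\ge\sum_j\big(\mu_j(t)-\varepsilon\|\Pi_{t+\varepsilon}\psi_j\|^2\big)_+^3 .
$$
Letting $\varepsilon\downarrow0$ gives $-\Phi'(t)\le3\sum_j\mu_j(t)^2\|\Pi_t\psi_j\|^2$.

Since $\Pi_t(T-t)_+=0$, the eigenvalue equation gives $\mu_j(t)\Pi_t\psi_j=\Pi_t(V-t)_+\psi_j$. Therefore
$$
-\Phi'(t)\le3\,\|\Pi_t(V-t)_+\|_2^2=3\iint\mathbf 1_{|\xi|^{2l}\le t}\;\operatorname{tr}(V(x)-t)_+^2\,\frac{dx\,d\xi}{(2\pi)^d}.
$$
Integrating over $t>0$ and letting $N\to\infty$, we obtain
$$
\sum_jE_j^3\le\iint\operatorname{tr}\big(V(x)-|\xi|^{2l}\big)_+^3\,\frac{dx\,d\xi}{(2\pi)^d}=L^{\rm cl}_{l,3,d}\int\operatorname{tr}V^{3+\kappa}dx.\qquad∎
$$

## References

[AL] M. Aizenman, E. H. Lieb, *On semi-classical bounds for eigenvalues of Schrödinger operators*, Phys. Lett. A 66 (1978).

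[BCDM] R. Benguria, I. Catto, J. Dolbeault, R. Monneau, *Oscillating minimizers of a fourth order problem invariant under scaling*, arXiv:math/0311192.

[CS] L. Caffarelli, L. Silvestre, *An extension problem related to the fractional Laplacian*, Comm. Partial Differential Equations 32 (2007).

[DV] M. D. Donsker, S. R. S. Varadhan, *On a variational formula for the principal eigenvalue for operators with maximum principle*, Proc. Natl. Acad. Sci. USA 72 (1975).

[FHJN] R. L. Frank, D. Hundertmark, M. Jex, P. T. Nam, *The Lieb–Thirring inequality revisited*, J. Eur. Math. Soc. 23 (2021); arXiv:1808.09017.

[FÖ] C. Förster, J. Östensson, *Lieb–Thirring inequalities for higher order differential operators*, arXiv:math-ph/0412054.

[GGM] V. Glaser, H. Grosse, A. Martin, *Bounds on the number of eigenvalues of the Schrödinger operator*, Comm. Math. Phys. 59 (1978).

[GK] I. C. Gohberg, M. G. Krein, *Introduction to the Theory of Linear Nonselfadjoint Operators*, Amer. Math. Soc., 1969.

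[H] O. Heinävaara, *Convolution comparison measures*, arXiv:2602.10373.

[HLÖ] J. Hoppe, A. Laptev, J. Östensson, *Solitons and the removal of eigenvalues for fourth-order differential operators*, Int. Math. Res. Not. (2006).

[HLT] D. Hundertmark, E. H. Lieb, L. E. Thomas, *A sharp bound for an eigenvalue moment of the one-dimensional Schrödinger operator*, Adv. Theor. Math. Phys. 2 (1998).

[HLW] D. Hundertmark, A. Laptev, T. Weidl, *New bounds on the Lieb–Thirring constants*, Invent. Math. 140 (2000).

[Ka] S. Karlin, *Total Positivity*, Stanford University Press, 1968.

[LT] E. H. Lieb, W. Thirring, *Inequalities for the moments of the eigenvalues of the Schrödinger Hamiltonian and their relation to Sobolev inequalities*, in Studies in Mathematical Physics, Princeton, 1976.

[LW] A. Laptev, T. Weidl, *Sharp Lieb–Thirring inequalities in high dimensions*, Acta Math. 184 (2000).

[NB] *A Non-Commutative Binomial Theorem, Extensions, and Applications*, arXiv:2611.33774.

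[NW] Y. Netrusov, T. Weidl, *On Lieb–Thirring inequalities for higher order operators with critical and subcritical powers*, Comm. Math. Phys. 182 (1996).

[OA] OpenAI, *Sharp one-dimensional Lieb–Thirring constants*, preprint, September 2026.

[ÖY] J. Östensson, D. R. Yafaev, *A trace formula for differential operators of arbitrary order*, arXiv:1104.5439.

[RS] L. Read, M. R. Schulz, *The sharp one-dimensional Lieb–Thirring inequality for the sum of eigenvalues*, arXiv:2609.10478.
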